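\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}

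\title{Robust Exponential Mixing by Steady Flows\\ with Finitely Many Fourier Modes on the Three-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that exponential mixing by a steady incompressible flow on $\T^3$ can be stable under perturbation, and can be achieved with finitely many Fourier modes. Among the smooth divergence-free fields invariant under the cubic space group $P2_13$, there is a nonempty open set all of whose members mix exponentially. This set contains trigonometric polynomials. It also contains, up to a constant factor, the steady Navier--Stokes flows driven by one fixed finite-mode force at every sufficiently large viscosity. These results follow from a persistence theorem: near the mixer recently constructed by Jiang and Zhang, every field that retains sixteen heteroclinic orbits is exponentially mixing. The proof is a Dolgopyat-type argument that requires neither an Anosov model nor smooth strong foliations.
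\end{abstract}

\section{Introduction and main results}\label{sec:intro}

A steady incompressible flow in three dimensions can have chaotic particle paths. The classical models of this phenomenon, such as the ABC flows \cite{ABC}, are trigonometric polynomials with crystallographic symmetry. Numerically they show chaotic regions next to invariant tubes. It is natural to ask whether a flow of this kind can mix the entire fluid, and whether it can do so at an exponential rate.

Let $m$ be Lebesgue measure on $\T^3=\R^3/\Z^3$. For a smooth divergence-free field $Y$ with flow $\varphi^t$, put
\[
\Corr_Y(f,g;t)=\int f\,(g\circ\varphi^t)\,dm-\int f\,dm\int g\,dm .
\]

\begin{definition}\label{def:mixing}
The field $Y$ is \emph{exponentially mixing} if for each $0<\alpha<1$ there are $C,\gamma>0$ such that
\[
|\Corr_Y(f,g;t)|\le Ce^{-\gamma t}\|f\|_{C^\alpha}\|g\|_{C^\alpha}
\qquad(f,g\in C^\alpha(\T^3),\ t\ge0).
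\]
\end{definition}

The first exponential mixers on tori were time-dependent, and either nonsmooth \cite{EZ,ELM} or random \cite{BCG}. Jiang and Zhang \cite{JZ} recently constructed a smooth steady one on $\T^3$. Outside four invariant circles their flow is conjugate, with the same time parameter, to a smooth Anosov flow, which mixes exponentially by the theorem of Tsujii and Zhang \cite{TZ}.

That conjugacy is very rigid. For instance, the construction makes the eigenvalues at all sixteen equilibria agree up to sign. The argument therefore says nothing about nearby fields, such as Fourier truncations. It leaves open whether steady exponential mixing can survive perturbation, and whether it occurs for real-analytic or finite-mode fields. We answer these questions.

Let $G$ be the group of twelve isometries of $\T^3$ generated by
\[
(x_1,x_2,x_3)\mapsto(x_2,x_3,x_1),\qquad
(x_1,x_2,x_3)\mapsto(x_1+\tfrac12,\ \tfrac12-x_2,\ -x_3).
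\]
Its lift to $\R^3$ is the cubic space group $P2_13$. Let $\mathfrak X_G$ be the vector space of smooth $G$-invariant divergence-free fields, with the $C^\infty$ topology.

\begin{theorem}\label{thm:main}
There is a nonempty open set $\mathcal U\subset\mathfrak X_G$ such that every $Y\in\mathcal U$ is exponentially mixing. For every sufficiently large $R$, the set $\mathcal U$ contains a nonempty open subset of the finite-dimensional space of fields in $\mathfrak X_G$ of the form
\[
Y(x)=\sum_{k\in\Z^3,\ |k|\le R}\widehat Y(k)\,e^{2\pi ik\cdot x}.
\]
In particular, there are exponentially mixing steady flows on $\T^3$ whose velocity is a trigonometric polynomial.
\end{theorem}

We know of no earlier steady flow on $\T^3$ with finitely many Fourier modes that was proved to be mixing at any rate. Since $\mathcal U$ is open, it can also be reached by solving an equation of fluid motion.

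\begin{corollary}\label{cor:NS}
There are a trigonometric polynomial $\mathbf f$ and $\nu_0>0$ such that, for every $\nu\ge\nu_0$, the unique smooth mean-zero solution of
\[
-\nu\Delta\mathbf u+(\mathbf u\cdot\nabla)\mathbf u+\nabla p=\mathbf f,\qquad \operatorname{div}\mathbf u=0
\]
on $\T^3$ is exponentially mixing.
\end{corollary}

The symmetry has one purpose only. We call the fields produced by the construction of \cite{JZ} \emph{reference fields}; they are recalled in Section~\ref{sec:reference}. A reference field $X$ has four invariant circles, each made of four hyperbolic equilibria and four heteroclinic orbits. Each of these orbits is a branch of a one-dimensional unstable manifold and also of a one-dimensional stable manifold. Fix a small disc transverse to each orbit. For $Y$ near $X$, the continuations of the two branches meet the disc at two points. We say that \emph{the connections persist} if the two points coincide for all sixteen discs. This amounts to $32$ scalar equations.

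\begin{theorem}\label{thm:persist}
Every reference field $X$, including the field of \cite{JZ}, has a $C^\infty$ neighborhood in which each divergence-free field whose connections persist is exponentially mixing.
\end{theorem}

For a suitable $X$ the four circles are the rotation axes of $G$, and then every $G$-invariant perturbation retains the connections.

\begin{remark}
Some restriction on the perturbation is to be expected. A volume-preserving three-dimensional flow that is transitive under all $C^1$-small volume-preserving perturbations is Anosov \cite{ArM}, and $\T^3$ carries no Anosov flow. The fields in Theorem~\ref{thm:main} have sixteen equilibria, so the problem of a nowhere-vanishing mixer on $\T^3$, raised in \cite{JZ}, is not addressed here. We also give no numerical value for $R$.
\end{remark}

We outline the proof. Blowing up the four circles, as in Fried \cite{Fr}, turns the perturbed flow into a suspension over a Lipschitz perturbation of a toral automorphism. The principle that hyperbolicity survives as long as heteroclinic connections survive is used by Berger and Turaev \cite{BT} for surface maps. Here the new roof function is in general discontinuous at four points, so \cite{TZ} does not apply. The exponential mixing theorems of \cite{AGY,AM} allow singular roofs, but they need a smooth strong stable foliation, which we do not have.

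We therefore estimate the temporal distance function directly. On a dynamical rectangle it equals the area times a slope $S$, up to a controlled error. The slope is a Birkhoff sum with heavy-tailed terms, which come from passages near the equilibria. One periodic orbit with nonzero mean slope forces a lower bound at all scales. We then run Dolgopyat's argument \cite{D} at a scale that depends on $S$.

Several ingredients have known origins. The slope is a form of the longitudinal cocycle of Foulon and Hasselblatt \cite{FH}. Its role in mixing, and the use of a point-dependent scale, come from \cite{T,TZ}. The description of hyperbolic maps in cross form is that of Shilnikov and of Palis and Yoccoz \cite{PY}.

\paragraph{Notation.}
We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants. Once the field $Y$ is fixed, constants may depend on $Y$. They never depend on words, on the frequency $b$, or on the parameter $T$, unless this is stated.

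\paragraph{Organization of the paper.}
Section~\ref{sec:reference} constructs a symmetric reference field. Section~\ref{sec:return} describes the return map of a perturbation, and Section~\ref{sec:markov} builds a Markov model for it. Section~\ref{sec:temporal} estimates the temporal distance. Section~\ref{sec:dolgopyat} proves the high-frequency estimate. Section~\ref{sec:completion} deduces the main results.

\section{A symmetric reference flow}\label{sec:reference}

\subsection{The surgery of Jiang and Zhang}

Put
\[
A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad B=A^3,\qquad
\Sigma=\R^2/(2\Z)^2,\qquad P=\Z^2/(2\Z)^2 .
\]
Since $B\equiv I \pmod 2$, the four points of $P$ are fixed by $B$. We use orthonormal coordinates $(x,y)$ in which $B=\operatorname{diag}(\Lambda,\Lambda^{-1})$, where $\Lambda=e^\lambda=9+4\sqrt5>17$. A roof $\rho_0$ is \emph{admissible} if it is smooth, $\Z^2$-periodic and nonconstant, satisfies $\rho_0\ge1$, and equals $1$ near $\Z^2$.

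The next statement is proved in \cite[Sections~3--5]{JZ}. One particular roof is fixed there, but those sections use only its admissibility.

\begin{proposition}\label{prop:JZ}
In the suspension of $B$ with an admissible roof $\rho_0$, each closed orbit over $P$ has a tubular neighborhood with coordinates $(x,y,s)$, $s\in\R/\Z$. In these coordinates the vector field is $\lambda x\partial_x-\lambda y\partial_y+\partial_s$, and the volume is $dx\,dy\,ds$. Write $x+iy=re^{i\theta}$, remove the orbit, and glue in a new core circle using the coordinates
\[
\xi+i\eta=re^{2\pi is},\qquad z=-\theta .
\]
The resulting manifold $N$ is diffeomorphic to $\T^3$. The volume form and the vector field extend smoothly to $N$. Near each core the extended field $X$ is
\begin{equation}\label{eq:core}
\tfrac{d}{dt}(\xi+i\eta)=(\lambda\cos2z+2\pi i)(\xi+i\eta),\qquad \dot z=-\lambda\sin2z .
\end{equation}
\end{proposition}

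By Moser's theorem \cite{Mo} we may identify $N$ and its normalized volume with $(\T^3,m)$. A \emph{reference field} is any field $X$ obtained in this way. We denote the union of the four cores by $K$.

\subsection{Realizing the symmetry}

We use two classical facts. First, remove the orbit over $0$ from the mapping torus of $A$ on $\R^2/\Z^2$. The result is the complement of the figure-eight knot, and the meridian of the knot is the curve $\theta=\mathrm{const}$; see \cite[Section~5]{JZ}. Second, the orbifold $\T^3/G$ is $S^3$, with singular set the figure-eight knot and isotropy $\Z/3$; see \cite{Du,CHK}. The preimage of this knot in $\T^3$ consists of four disjoint closed geodesics, the axes of the rotations of order three in $G$.

\begin{proposition}\label{prop:symmetric}
There is a reference field $X\in\mathfrak X_G$ for which $K$ is the union of the four axes.
\end{proposition}

\begin{proof}
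Choose a smooth nonconstant $\Z^2$-periodic function $\rho_1\ge1/3$ that equals $1/3$ near $\Z^2$. Then $\rho_0=\rho_1+\rho_1\circ A+\rho_1\circ A^2$ is admissible. The suspension with roof $\rho_0$ is the quotient of $\Sigma\times\R$ by the cube of the map
\[
(q,s)\longmapsto(Aq,\ s-\rho_1(q)).
\]
This map and the translations by $\Z^2$ generate a group $G'$ of order $12$. It acts freely on the suspension and preserves the flow and the volume. The quotient is the suspension of $A$ on $\R^2/\Z^2$ with roof $\rho_1$.

The translations permute the four tubes and preserve their coordinates. On the tube over $0$, the displayed map is $(x,y,s)\mapsto(x,y,s-\frac13)$. In the new coordinates this is a rotation of order three about the core. Hence $G'$ acts smoothly on $N$.

Both $N/G'$ and $\T^3/G$ are therefore obtained by attaching $(D^2/(\Z/3))\times S^1$ to the figure-eight exterior along the meridian. A diffeomorphism between the exteriors can be made linear in the angular coordinates near the boundary. It preserves the meridian, so it extends to a diffeomorphism of the orbifolds.

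Consequently $N=\R^3/L$, where $L$ is a normal subgroup of index $12$ in $P2_13$. By Proposition~\ref{prop:JZ}, $L\cong\Z^3$. A normal abelian subgroup of a space group consists of translations, and the translation lattice $\Z^3$ has index $12$. Thus $L=\Z^3$, and we obtain a diffeomorphism $N\to\T^3$ that carries $G'$ to $G$ and $K$ to the axes.

The image of the normalized volume is a $G$-invariant volume form. In Moser's argument we may average the primitive over $G$. This gives a $G$-equivariant diffeomorphism carrying that form to $m$.
\end{proof}

\section{The return map on the blown-up section}\label{sec:return}

Fix any reference field $X$. Let $\widetilde\Sigma$ be the compact surface obtained from $\Sigma$ by replacing each point of $P$ with the circle $\{r=0\}$ of polar coordinates. A smooth function on $\widetilde\Sigma$ may be discontinuous at $P$ when viewed on $\Sigma$.

\begin{proposition}\label{prop:return}
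Let $Y$ be divergence-free and close to $X$, with persistent connections. Outside a union of four circles, its flow is smoothly conjugate to the suspension of a map $F$ of $\Sigma\setminus P$ with roof $\rho$. The volume corresponds to a multiple of $\omega\times dt$, where $\omega$ is an $F$-invariant area form. As $Y\to X$, the following hold.
\begin{enumerate}
\item The map $F$, the roof $\rho$ and the density of $\omega$ are smooth on $\widetilde\Sigma$. They converge in $C^\infty(\widetilde\Sigma)$ to the lift of $B$, to $\rho_0$ and to $1$.
\item On $\Sigma$ we have $F=B+\psi$, and $\varepsilon:=\|\psi\|_\infty+\Lip(\psi)\to0$.
\item On a fixed disc about each point of $P$,
\[
F(x,y)=(e^{\lambda_1}x,\ e^{-\lambda_2}y),
\]
where $\lambda_1,\lambda_2$ are smooth functions of $(r,\theta)$ that converge to $\lambda$ in $C^\infty$.
\item We may arrange that $\omega=dx\wedge dy$ on a prescribed small closed box $Q$ disjoint from these discs.
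\end{enumerate}
\end{proposition}

\begin{proof}
The one-dimensional invariant manifolds of the equilibria depend continuously on $Y$ in $C^\infty$. Since the connections persist, these manifolds form four smooth invariant circles close to $K$. After a diffeomorphism close to the identity, $Y$ is tangent to $K$ and preserves a smooth volume form close to the original one.

The $(\xi,\eta)$-components of $Y$ now vanish on $K$. Hence, in the coordinates $(r,s,z)$, the quantities $\dot r/r$, $\dot s$ and $\dot z$ are smooth up to $r=0$ and depend continuously on $Y$. So $Y$ lifts to a smooth field on the blow-up of $N$ along $K$, tangent to the boundary.

The lift of $X$ is the suspension of the lift of $B$ to $\widetilde\Sigma$, with roof $\rho_0$. Therefore $\widetilde\Sigma$ is a global cross-section for the lift of $Y$ as well. Let $F$ and $\rho$ be the return map and the return time, and let $\omega$ be the suitably normalized flux form. Near the boundary, $\omega$ is $r\,dr\wedge d\theta$ times a smooth positive function. This proves (i).

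Near a point of $P$ we have $F-B=r\,\widetilde\psi(r,\theta)$, where $\widetilde\psi\to0$ in $C^\infty$. Since $|\nabla r|=|r\nabla\theta|=1$, this gives (ii).

The lift of $B$ has four hyperbolic fixed points on each boundary circle. Their invariant curves transverse to the boundary are the four half-axes. The corresponding curves of $F$ are graphs $\theta=\theta_i(r)$ close to these. Straighten them by a diffeomorphism of $\widetilde\Sigma$ close to the identity. Then the first component of $F$ is $r$ times a smooth function that vanishes where $\cos\theta=0$, so it is $x$ times a smooth function of $(r,\theta)$. The same applies to the second component, and (iii) follows.

For (iv), replace the coordinate $x$ on $Q$ by the integral in $x$ of the density of $\omega$, and extend this change of coordinates with a cutoff. Both coordinate changes preserve (i) and (ii).
\end{proof}

\section{A Markov model with uniform bounds}\label{sec:markov}

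\subsection{Chains of maps in cross form}

A \emph{step} is a pair of smooth functions $\sx(u,s),\sy(u,s)$ such that
\begin{equation}\label{eq:contract}
|\partial_u\sx|+|\partial_s\sx|\le\tfrac19,\qquad |\partial_u\sy|+|\partial_s\sy|\le\tfrac19 .
\end{equation}
It represents the map $(\sx(u,s),s)\mapsto(u,\sy(u,s))$. An orbit through $m$ consecutive steps is a solution of the \emph{chain equations}
\begin{equation}\label{eq:chain}
x_{i-1}=\sx_i(x_i,y_{i-1}),\qquad y_i=\sy_i(x_i,y_{i-1}),\qquad x_m=u,\quad y_0=s .
\end{equation}
By the maximum principle, $(x_0,y_m)$ satisfies \eqref{eq:contract} as a function of $(u,s)$. A tangent direction of slope $\kappa_0\in[-\frac19,\frac19]$ is carried to slopes $\kappa_i$ in the same interval, where
\begin{equation}\label{eq:slope}
\kappa_i=\partial_u\sy_i+\frac{\kappa_{i-1}\,\partial_s\sy_i\,\partial_u\sx_i}{1-\kappa_{i-1}\partial_s\sx_i}.
\end{equation}
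Taking $\kappa_0=0$, we get
\begin{equation}\label{eq:product}
\frac{\partial x_0}{\partial u}=\prod_{i=1}^m\frac{\partial_u\sx_i}{1-\kappa_{i-1}\partial_s\sx_i}.
\end{equation}

\begin{lemma}\label{lem:chain}
Let the steps depend smoothly on a parameter $\tau$. Suppose that their derivatives of each positive order in $(u,s,\tau)$, at the points of the orbit, are bounded independently of $i$. Regard $Z_i=(x_i,y_i,\kappa_i)$ as a function of $(u,s,\kappa_0,\tau)$. Then each derivative of $Z_i$ of positive order is bounded independently of $i$ and $m$. It is $O(2^{-i})$ if it involves $s$ or $\kappa_0$, and it is $O(2^{i-m})$ if it involves $u$.
\end{lemma}

\begin{proof}
Equations \eqref{eq:chain} and \eqref{eq:slope} have the form $Z=\Phi(Z)$, where $\Phi_i$ depends only on $Z_{i-1},Z_i,Z_{i+1}$, on $\tau$ and, at the two ends, on the data $(u,s,\kappa_0)$. Equations \eqref{eq:chain} do not involve the slopes. So, after dividing the slopes by a large constant, $D\Phi$ has norm at most $1/4$ on $\ell^\infty$. It then has norm at most $1/2$ on $\ell^\infty$ weighted by $2^{i}$ or by $2^{m-i}$. Thus $(I-D\Phi)^{-1}$ has norm at most $2$ on all three spaces.

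Differentiate the equation and use induction on the order. The source term at $i$ is a sum of products of bounded derivatives of $\Phi_i$ with lower-order derivatives of $Z_{i-1},Z_i,Z_{i+1}$. If the derivative involves an end datum, then each product contains a factor differentiated in that datum, or is located at that end. The source therefore has the required decay.
\end{proof}

\subsection{The return branches}

Fix a Markov partition $\{\Pi_i\}$ for $B$ into small rectangles with sides parallel to the axes \cite{AW}. Its transition matrix is irreducible with spectral radius $\Lambda$. Choose a rectangle $\Pi_0$, with coordinates centered at its center, such that $Q=2\Pi_0$ is disjoint from the discs of Proposition~\ref{prop:return}.

Let $\A$ be the countable set of admissible itineraries $e=(0,i_1,\dots,i_{n-1},0)$ with all $i_j\ne0$, and put $n(e)=n$. We call its elements \emph{letters}. The number of admissible itineraries of length $n$ that avoid $0$ is $O(\Lambda_1^n)$ for some $\Lambda_1<\Lambda$.

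For $e\in\A$, let $q_0,\dots,q_n$ be the $B$-orbit with itinerary $e$ for which $y(q_0)=0$ and $x(q_n)=0$. The points $z_j=q_j+(x_j,y_j)$ form an $F$-orbit if
\begin{equation}\label{eq:shadow}
x_j=\Lambda^{-1}\bigl(x_{j+1}-\psi_1(z_j)\bigr),\qquad y_{j+1}=\Lambda^{-1}y_j+\psi_2(z_j).
\end{equation}
Prescribe $(x_n,y_0)=(u,s)\in Q$. The right sides form a contraction of $\ell^\infty$ with constant $\Lambda^{-1}+O(\varepsilon)$. There is thus a unique solution, and it lies within $O(\varepsilon)$ of the solution for $\psi=0$. The orbit avoids the fixed set $P$, so it depends smoothly on $(u,s)$. Define
\[
\sx_e=x(z_0),\qquad \sy_e=y(z_n),\qquad R_e=\sum_{j<n}\rho(z_j),\qquad p_e=\partial_u\sx_e,
\]
and put $p(e)=p_e(0,0)$.

\begin{proposition}\label{prop:letters}
If $Y$ is close enough to $X$, the following hold.
\begin{enumerate}
\item Each $(\sx_e,\sy_e)$ maps $Q$ into $\frac34Q$ and satisfies \eqref{eq:contract} with $\frac1{10}$ in place of $\frac19$. Moreover, $p_e=\partial_s\sy_e>0$.
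\item There is $\vartheta>0$ with $\sum_ep(e)^{1-\vartheta}<\infty$, and $R_e\le C\log(1/p(e))$.
\item The derivatives of each positive order of $\sx_e$, $\sy_e$, $\log p_e$ and $R_e$ are bounded uniformly in $e$.
\item There are letters $d^\pm$ for which $\sx_{d^+}(Q)$ and $\sx_{d^-}(Q)$ are disjoint, and letters $e^\pm$ for which $\sy_{e^+}(Q)$ and $\sy_{e^-}(Q)$ are disjoint.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\psi=0$, the branches contract the sides of $\Pi_0$ into themselves by the factor $\Lambda^{-n(e)}<1/17$, and their images cover each side up to a null set. This gives the inclusion in (i). It also gives (iv), by choosing branches near opposite ends of a side. Both properties survive a change of size $O(\varepsilon)$.

The derivative bounds in (i) follow from \eqref{eq:shadow}, and they hold in the same way for any orbit segment of $F$ that avoids $P$. The identity $\partial_u\sx_e=\partial_s\sy_e$ expresses the invariance of $dx\wedge dy$. Expansion along horizontal cones gives $0<p_e\le(\Lambda-O(\varepsilon))^{-n(e)}$. This implies (ii) when $\varepsilon$ is small compared with $\Lambda-\Lambda_1$.

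To prove (iii), fix $(u,s)$. Let $D$ be the union of the squares $\max(|x|,|y|)<\delta$ about the points of $P$, where $\delta$ is so small that the normal form of Proposition~\ref{prop:return}(iii) holds on the squares enlarged by the factor $4\Lambda$. Cut the orbit at all times when it is outside $D$. Each piece is either a single iterate outside $D$ or a complete passage through $D$. We claim that (iii) holds, at the point in question, for the cross form of each piece and for the sum of $\rho$ along it. For single iterates this follows from compactness.

A passage $z_{j_0},\dots,z_{j_1}$ stays in one open quadrant, and $|y(z_{j_0})|\asymp|x(z_{j_1})|\asymp1$. In the coordinates $(\log|x|,\log|y|)$, the map $F$ adds the vector $(\lambda_1,-\lambda_2)$. The coordinate vector fields are
\[
x\partial_x=\cos^2\theta\;r\partial_r-\sin\theta\cos\theta\,\partial_\theta,\qquad
y\partial_y=\sin^2\theta\;r\partial_r+\sin\theta\cos\theta\,\partial_\theta .
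\]
Hence every derivative of positive order of $\lambda_1$, $\lambda_2$ or $\rho$ in these coordinates is $O(r+|\sin2\theta|)$.

Along the passage, $|x|$ grows and $|y|$ decreases geometrically. So the sum of $r+|\sin2\theta|$ over the passage is bounded, independently of its length. By the discrete Gronwall inequality, in logarithmic coordinates all partial compositions have bounded derivatives of each positive order. The same is then true of the sum of $\rho$. Since $\lambda_i-\lambda$ is small in $C^1$, the differential of the full composition is uniformly close to the identity. Its cross form in logarithmic coordinates therefore has bounded derivatives too.

Return to the original coordinates, recalling that $|u|\asymp|s|\asymp1$. The functions $\sx$ and $\sy$ are exponentials of functions with bounded derivatives, and they are bounded. Also
\[
\log\partial_u\sx=\log|\sx|-\log|u|+\log\frac{\partial\log|\sx|}{\partial\log|u|}
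\]
has bounded derivatives. This proves the claim.

Now apply Lemma~\ref{lem:chain} to the chain of pieces. It gives the bounds for $\sx_e$ and $\sy_e$. By \eqref{eq:product}, both $\log p_e$ and $R_e$ are sums over the pieces. The derivatives of their $i$th terms are $O(2^{-i}+2^{i-m})$, which is summable.
\end{proof}

\subsection{Words and the symbolic flow}

For a word $w=e_1\cdots e_m$ in $\A$, write $|w|=m$ and solve \eqref{eq:chain} in $Q$. This defines $\sx_w$, $\sy_w$, $p_w=\partial_u\sx_w$ and $R_w=\sum_iR_{e_i}(x_i,y_{i-1})$. Put $p(w)=p_w(0,0)$ and $R(w)=R_w(0,0)$.

A block of a longer word is itself a chain, with different end data $(u,s,\kappa_0)$. Hence \eqref{eq:product} and Lemma~\ref{lem:chain} give
\begin{equation}\label{eq:pw}
|\nabla\log p_w|\le C,\qquad p(vw)\asymp p(v)p(w),\qquad p(w)\le C\,8^{-m}p(e_i)\quad(1\le i\le m).
\end{equation}

Let $\sigma$ be the shift. For $\mathbf e\in\A^\Z$, solve the bi-infinite chain equations and put
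\[
\pi(\mathbf e)=(x_0,y_0)\in Q,\qquad \mathcal R(\mathbf e)=R_{e_1}(x_1,y_0).
\]
We denote one-sided sequences by $c=c_1c_2\cdots$, and cylinders by $[w]$. We call a function of $c$ \emph{locally H\"older} if its oscillation on $[w]$ is $O(2^{-\beta|w|})$ for $|w|\ge1$. The exponent $\beta\in(0,\frac12]$ will be fixed in Section~\ref{sec:completion}.

\begin{proposition}\label{prop:symbolic}
Up to null sets, $\pi$ identifies the flow of $Y$ with the suspension of $(\A^\Z,\sigma,\mu)$ with roof $\mathcal R$, where $\mu$ is an invariant probability measure. Moreover:
\begin{enumerate}
\item We have $\mu([w])\asymp p(w)$. The transfer operator of the one-sided shift is
\[
\LL f(c)=\sum_eJ(ec)f(ec),
\]
where $J(ec)\asymp p(e)$ and $\log J$ is locally H\"older. It has a spectral gap on bounded H\"older functions.
\item The limit $r(c)=\lim_n\bigl(R(c_1\cdots c_n)-R(c_2\cdots c_n)\bigr)$ exists, is locally H\"older, and equals $R(c_1)+O(1)$. We have $\mathcal R=r+\chi_0-\chi_0\circ\sigma$ for a bounded H\"older function $\chi_0$ on $\A^\Z$.
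\end{enumerate}
\end{proposition}

\begin{proof}
Solving \eqref{eq:shadow} along complete orbits, and conversely shadowing $F$-orbits by $B$-orbits, gives a homeomorphism $H_0$ within $O(\varepsilon)$ of the identity such that $F\circ H_0=H_0\circ B$. The sets $H_0(\Pi_i)$ form a Markov partition for $F$. By cone expansion, $H_0$ sends stable and unstable segments into Lipschitz graphs, so the boundaries have zero area.

The points with a given itinerary of length $n$ have area $O((\Lambda-O(\varepsilon))^{-n})$. Hence almost every point visits $H_0(\Pi_0)$. The first return map to this set is coded by $\A^\Z$ through $\pi$, and $\mu$ is the normalized area.

The set of points $(\sx_w(u,s),s)$ with $(u,s)\in Q$ contains $\pi([w])$. Its part with $(u,s)\in\frac12\Pi_0$ is contained in $\pi([w])$ up to a null set. Indeed, the shadowing $B$-orbit has end data within $O(\varepsilon)$ of $(u,s)$, hence in $\Pi_0$, so it follows the itinerary $w$. Both sets have area $\asymp p(w)$.

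Compare the $i$th terms of $R(c_1\cdots c_n)$ and $R(c_2\cdots c_n)$, indexed by the letter $c_i$. By Lemma~\ref{lem:chain} they differ by $O(2^{-i})$ for $i\ge2$. Each changes by $O(2^{i-k})$ if the letters after $c_k$ are altered. This proves the assertions about $r$.

The same argument, applied to the logarithm of \eqref{eq:product}, shows that
\[
\lim_n\log\frac{p(c_1\cdots c_n)}{p(c_2\cdots c_n)}
\]
is a locally H\"older potential whose Birkhoff sum along $w$ is $\log p(w)+O(1)$. So $\mu$ is its invariant Gibbs measure. The rest of (i) is the Ruelle--Perron--Frobenius theorem for the full shift on a countable alphabet \cite[Chapter~2]{MU}.

Finally, let $\chi_0(\mathbf e)$ be the sum over $i\ge1$ of the differences between the values of $R_{e_i}$ on the orbit of $\pi(\mathbf e)$ and on the orbit with the same future and $y_0=0$. The terms are $O(2^{-i})$. So $\chi_0$ is bounded and H\"older, and the cohomology relation follows by telescoping.
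\end{proof}

\section{The temporal distance}\label{sec:temporal}

Write $r_n=\sum_{i<n}r\circ\sigma^i$. For a nonempty word $w$, finite and possibly empty words $a,a'$, and sequences $c,c'$, define
\[
\Delta(a,a';w;c,c')=r_{|a|}(awc)-r_{|a'|}(a'wc)-r_{|a|}(awc')+r_{|a'|}(a'wc').
\]
Equivalently, $\Delta$ is the limit of
\begin{equation}\label{eq:cross}
R(awc)-R(a'wc)-R(awc')+R(a'wc')
\end{equation}
over finite truncations of $c$ and $c'$. It measures the failure of a small stable--unstable quadrilateral to close up in the flow direction.

\subsection{The slope of a word}

Since $\partial_u\sx_e=\partial_s\sy_e$, there is a generating function $W_e$ on $Q$ with $\partial_sW_e=\sx_e$ and $\partial_uW_e=\sy_e$. Deform it to
\[
W_e^\tau=W_e+\tau R_e .
\]
By Proposition~\ref{prop:letters}, for $|\tau|\le\tau_0$ the deformed steps map $Q$ into itself and satisfy the hypotheses of Lemma~\ref{lem:chain}, uniformly in $e$.

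The chain equations are the critical point equations of
\[
\sum_{i=1}^mW^\tau_{e_i}(x_i,y_{i-1})-\sum_{i=1}^{m-1}x_iy_i .
\]
The critical value $W_w^\tau(u,s)$ generates the deformed step of $w$, and $\partial_\tau W_w^\tau=R_w$ at $\tau=0$. Define
\[
S_w=\partial_\tau\log p_w^\tau\big|_{\tau=0}=\frac{\partial_u\partial_sR_w}{p_w},\qquad S(w)=S_w(0,0),
\]
and
\[
E(w)=\sum_{i=1}^m\frac{2^{-i}+2^{i-m-1}}{p(e_i)}\ge1,\qquad M(w)=p(w)\bigl(|S(w)|+E(w)\bigr).
\]
The quantity $E(w)$ is large when $w$ has an unlikely letter near one of its ends.

\begin{lemma}\label{lem:slope}
For all nonempty words $v$ and $w=e_1\cdots e_m$,
\begin{gather}
|S(w)|\le C\sum_ip(e_i)^{-1},\qquad \sup_Q|S_w-S(w)|\le CE(w),\label{eq:S1}\\
|S(vw)-S(v)-S(w)|\le C\bigl(E(v)+E(w)\bigr),\label{eq:S2}\\
M(w)\le C4^{-|w|},\qquad M(vw)\le C4^{-|v|}M(w),\qquad M(w)\le C\,\frac{E(w)}{p(v)^{2}}\,M(wv).\label{eq:M}
\end{gather}
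\end{lemma}

\begin{proof}
Differentiate the logarithm of \eqref{eq:product} in $\tau$. The $i$th term of $S_w$ is
\[
\frac{\partial_u\partial_sR_{e_i}}{p_{e_i}}(x_i,y_{i-1})
\]
plus a uniformly bounded and uniformly Lipschitz function of $Z_{i-1},Z_i$ and their $\tau$-derivatives. The displayed quotient and its gradient are $O(1/p(e_i))$. This gives the first bound.

Now change the end data of the chain and their $\tau$-derivatives by bounded amounts. By Lemma~\ref{lem:chain}, the $i$th term changes by $O((2^{-i}+2^{i-m})/p(e_i))$. This proves the second bound in \eqref{eq:S1}. Applied to the two blocks of $vw$, it also proves \eqref{eq:S2}.

By \eqref{eq:pw}, $p(v)\sum_ip(v_i)^{-1}\le C|v|8^{-|v|}$. Also $E(vw)\le E(w)+\sum_ip(v_i)^{-1}$. Together with \eqref{eq:S1} and \eqref{eq:S2}, these give \eqref{eq:M}.
\end{proof}

\begin{proposition}\label{prop:bilinear}
For all $a,a',w,c,c'$ there is a number $\mathfrak a$ with $|\mathfrak a|\le Cp(w)$ such that
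\begin{equation}\label{eq:bilinear}
\bigl|\Delta(a,a';w;c,c')-\mathfrak a\,S(w)\bigr|\le Cp(w)E(w).
\end{equation}
If $a,a'$ end with $e^-,e^+$ and $c,c'$ begin with $d^-,d^+$, then $|\mathfrak a|\ge c_0\,p(w)$ for a constant $c_0>0$.
\end{proposition}

\begin{proof}
It suffices to prove this for \eqref{eq:cross} with finite $c,c'$, with uniform constants. Put $W_\emptyset=0$. For $t_1,t_2\in[0,1]$, let
\begin{align*}
W^-(x)&=(1-t_1)W_a^\tau(x,0)+t_1W_{a'}^\tau(x,0),\\
W^+(y)&=(1-t_2)W_c^\tau(0,y)+t_2W_{c'}^\tau(0,y).
\end{align*}
Let $\mathcal W^\tau(t_1,t_2)$ be the critical value of
\[
W^-(x)+W_w^\tau(u,s)+W^+(y)-xs-uy .
\]
The critical point solves the contracting system
\[
s=(W^-)'(x),\qquad x=\sx_w^\tau(u,s),\qquad y=\sy_w^\tau(u,s),\qquad u=(W^+)'(y).
\]
It is unique, and its $\tau$-derivative is bounded. At the four corners of $[0,1]^2$, the values of $\partial_\tau\mathcal W^\tau|_{\tau=0}$ are the four terms of \eqref{eq:cross}. Thus \eqref{eq:cross} equals
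\[
\partial_\tau\big|_{\tau=0}\iint\partial_{t_1}\partial_{t_2}\mathcal W^\tau\,dt_1\,dt_2 .
\]

We have $\partial_{t_1}\mathcal W^\tau=(W^\tau_{a'}-W^\tau_a)(x,0)$. Put $k_\pm=(W^\pm)''$, and
\[
\delta^-=(\sy^\tau_{a'}-\sy^\tau_a)(x,0),\qquad \delta^+=(\sx^\tau_{c'}-\sx^\tau_c)(0,y).
\]
Differentiating the system in $t_2$ and solving for $\partial_{t_2}x$ gives
\[
\partial_{t_1}\partial_{t_2}\mathcal W^\tau=\frac{\delta^-\delta^+}{\mathfrak d}\,p_w^\tau(u,s),
\]
where
\[
\mathfrak d=(1-k_-\partial_s\sx_w^\tau)(1-k_+\partial_u\sy_w^\tau)-k_-k_+(p^\tau_w)^2 .
\]
By \eqref{eq:contract}, $\frac12\le\mathfrak d\le2$. By Lemma~\ref{lem:chain}, $\delta^\pm$, $\mathfrak d$ and their total $\tau$-derivatives are bounded. By \eqref{eq:pw} and \eqref{eq:S1}, the total $\tau$-derivative of $p_w^\tau(u,s)$ at $0$ is $p_w(u,s)(S(w)+O(E(w)))$. This proves \eqref{eq:bilinear} with
\[
\mathfrak a=\iint\delta^-\delta^+\,\mathfrak d^{-1}p_w\,dt_1\,dt_2\Big|_{\tau=0}.
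\]
In the last case of the statement, $\delta^\pm$ have constant signs and are bounded away from zero, by Proposition~\ref{prop:letters}(iv).
\end{proof}

\subsection{A lower bound at every scale}

\begin{lemma}\label{lem:periodic}
There is a word $v_*$ such that, for every $Y$ close enough to $X$,
\[
S(v_*^n)=nS_*+O(1)\qquad\text{with }S_*\ne0 .
\]
\end{lemma}

\begin{proof}
Let $v$ be any word. By Lemma~\ref{lem:chain}, the terms of $S(v^n)$ approach those of the periodic solution of \eqref{eq:chain} and \eqref{eq:slope}, exponentially fast in the distance to the ends. Hence $S(v^n)=nS_*+O(1)$, where $S_*$ is the sum over one period. This number is determined by finitely many letters, whose orbits stay away from $P$. It therefore depends continuously on $Y$, and it suffices to treat $Y=X$.

In that case $z_j=q_j+(\Lambda^{j-n}u,\Lambda^{-j}s)$ and $p_w=\Lambda^{-n}$. So $S_*$ is the sum of $\partial_x\partial_y\rho_0$ over the periodic $B$-orbit coded by $v$. Suppose that all these sums vanish. Repeating an arbitrary periodic itinerary many times and closing it through $\Pi_0$, we see that the sum vanishes over every periodic orbit. By the Liv\v sic theorem \cite[Section~19.2]{KH}, $\partial_x\partial_y\rho_0$ is then a coboundary with a continuous transfer function.

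Consequently its Fourier coefficients sum to zero along each nonzero $B$-orbit in the dual lattice. On such an orbit, the multiplier $k_xk_y$ is constant and nonzero. So the coefficients of $\rho_0$ also sum to zero along each such orbit. Summing over the orbits shows that $\rho_0(0)$ is the mean of $\rho_0$. This is impossible, since $\rho_0$ is nonconstant and $\rho_0\ge1=\rho_0(0)$.
\end{proof}

From now on $Y$ is fixed, so close to $X$ that all the preceding results apply.

\begin{proposition}\label{prop:lower}
There are $C_1>0$ and a finite set $\A_0\subset\A$ with the following property. If $T\ge1$ and $E(w)\le e^T$, then there are words $h,h',v,v'$ in $\A_0$, of length at most $C_1T$, such that
\[
|\Delta(ah,a'h';w;vc,v'c')|\ge e^{-C_1T}M(w)\qquad\text{for all }a,a',c,c'.
\]
The words $v$ and $v'$ differ only in their last letter.
\end{proposition}

\begin{proof}
Fix a letter $d$, put $t=\lceil2T\rceil$, and let $w_1=d^twd^t$. Then $E(v_*^nw_1)\le C'$ for all $n\ge0$, where $C'$ is independent of $n$, $w$ and $T$. Moreover $S(w_1)=S(w)+O(e^T)$ and $p(w_1)\ge e^{-CT}p(w)$. Hence
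\[
p(w_1)\bigl(1+|S(w_1)|\bigr)\ge e^{-CT}M(w).
\]

Let $S_0=1+2CC'/c_0$, with $C$ and $c_0$ as in Proposition~\ref{prop:bilinear}. If $|S(w_1)|\ge S_0$, put $w_2=w_1$. Otherwise put $w_2=v_*^nw_1$. By Lemma~\ref{lem:periodic} and \eqref{eq:S2}, we can choose $n$ independently of $w$ and $T$ so that $|S(w_2)|\ge S_0$. In both cases $|S(w_2)|\ge\max(S_0,|S(w_1)|)$ and $p(w_2)\asymp p(w_1)$. Proposition~\ref{prop:bilinear} now gives
\[
|\Delta(ae^-,a'e^+;w_2;d^-c,d^+c')|\ge\tfrac12c_0\,p(w_2)|S(w_2)|\ge e^{-CT}M(w).
\]
By \eqref{eq:cross}, letters can be moved from the middle word into the pasts and the futures without changing $\Delta$. Doing so with the letters added to $w$ proves the result.
\end{proof}

Define
\[
\osc(w)=\sup_{a,a',c,c'}|\Delta(a,a';w;c,c')|,\qquad \Theta(w)=\sup_v2^{|v|}\osc(vw),
\]
where $v$ may be empty. By the definitions, \eqref{eq:M} and the last two propositions,
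\begin{gather}
\Theta(ew)\le\tfrac12\Theta(w),\qquad \Theta(we)\le\Theta(w),\label{eq:Theta1}\\
\Theta(w)\le CM(w),\qquad \Theta(w)\ge e^{-C_1T}M(w)\quad\text{if }E(w)\le e^T .\label{eq:Theta2}
\end{gather}

\section{Cancellation at high frequency}\label{sec:dolgopyat}

For complex $\zeta$, put $\LL_\zeta f=\LL(e^{-\zeta r}f)$. Let $\|f\|_\beta$ be the sum of $\sup|f|$ and of $\sup_w2^{\beta|w|}\sup_{c,c'\in[w]}|f(c)-f(c')|$.

\begin{proposition}\label{prop:dolgopyat}
There are $b_0,C,\gamma>0$ such that
\[
\|\LL_{ib}^nf\|_{L^2(\mu)}\le C|b|^Ce^{-\gamma n}\|f\|_\beta\qquad(|b|\ge b_0,\ n\ge0).
\]
\end{proposition}

By conjugation we may assume that $b>0$.

\subsection{Stopping words}

Let $J_n=\prod_{i<n}J\circ\sigma^i$. There is $C_J$ such that
\[
|\log J_n(hc)-\log J_n(hc')|\le C_J2^{-\beta|w|}\qquad(|h|=n,\ c,c'\in[w]).
\]
Put $C_*=8C_J+4$ and
\[
D(w)=b\,\Theta(w)+2^{-\beta|w|}.
\]
Then $D(ew)\le2^{-\beta}D(w)$ and $D(we)\le D(w)$.

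Call $w$ \emph{small} if $C_*D(w)\le1$. A \emph{stopping word} is a small word with no small proper prefix. By \eqref{eq:M} and \eqref{eq:Theta2}, every sequence begins with a unique stopping word, and its length is at most $C\log b$. Fix $\ell_0$ with $C_*2^{-\beta\ell_0}\le\frac12$. Then
\begin{equation}\label{eq:notsmall}
b\,\Theta(w)\ge1/(2C_*)\qquad\text{if $w$ is not small and }|w|\ge\ell_0 .
\end{equation}

Let $T$ be a large parameter. A stopping word $w$ is \emph{good} if $E(w)\le e^{2T}$. We claim that, for $b\ge b_0(T)$, every good word satisfies $bM(w)\ge e^{-CT}$. If $|w|\le\ell_0$, this holds because $p(w)$ is bounded below in terms of $T$. Otherwise write $w=w^-e$. Both $E(w^-)$ and $1/p(e)$ are at most $2e^{2T}$. The claim follows from \eqref{eq:notsmall} for $w^-$, from \eqref{eq:Theta2}, and from the last inequality in \eqref{eq:M}.

Proposition~\ref{prop:lower} therefore assigns to each good $w$ words $h,h',v,v'$ in $\A_0$, of length at most $2C_1T$, such that
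\begin{equation}\label{eq:UNI}
e^{-C_2T}\le b\,|\Delta(ah,a'h';w;vc,v'c')|\le b\,\Theta(w)\le1
\end{equation}
for all $a,a',c,c'$. Here $C_2$ is independent of $T$.

\subsection{The gain in one block}

Let $\mathcal C$ be the set of pairs $(f,H)$ of bounded functions with $H>0$ and $|f|^2\le H$, such that
\[
H(c)\le e^{C_*D(w)}H(c'),\qquad |f(c)-f(c')|\le C_*D(w)\sqrt{H(c')}
\]
for every small $w$ and all $c,c'\in[w]$.

\begin{lemma}\label{lem:block}
Let $n_0=\lceil C_3T\rceil$, where $C_3$ is a large constant independent of $T$. There is $\eta=\eta(T)>0$ with the following property. For every $(f,H)\in\mathcal C$ there is a function $\chi$ such that
\[
(\LL_{ib}^{n_0}f,\ \chi\LL^{n_0}H)\in\mathcal C .
\]
For each good $w$, the function $\chi$ equals $1-\eta$ on one of the cylinders $[wv]$, $[wv']$. It equals $1$ everywhere else.
\end{lemma}

\begin{proof}
For words $g$ of length $n_0$, put $V_g(c)=e^{-ibr_{n_0}(gc)}f(gc)$. Let $\bar V=\LL_{ib}^{n_0}f$ and $\bar H=\LL^{n_0}H$. Since $\sum_gJ_{n_0}(gc)=1$,
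\begin{equation}\label{eq:variance}
\bar H(c)-|\bar V(c)|^2=\sum_gJ_{n_0}(gc)\Bigl(|V_g(c)-\bar V(c)|^2+H(gc)-|V_g(c)|^2\Bigr).
\end{equation}
In particular $|\bar V|^2\le\bar H$.

Let $w$ be good. Extend $h$ and $h'$ on the left, by letters of $\A_0$, to length $n_0$. Their weights $J_{n_0}$ are at least some $J_*(T)>0$. Put $\delta=(\eta/J_*)^{1/2}$, which will be small. If $|\bar V(c)|^2>(1-\eta)\bar H(c)$, then \eqref{eq:variance} gives
\[
V_h(c)/V_{h'}(c)=1+O(\delta),\qquad H(gc)\le4|f(gc)|^2\quad(g=h,h').
\]
Suppose that this happens both at some $c\in[wv]$ and at some $c'\in[wv']$. Since $C_*D(gw)\le2^{-\beta n_0}$, the definition of $\mathcal C$ gives $f(gc)/f(gc')=1+O(2^{-\beta n_0})$ for $g=h,h'$. It follows that
\[
e^{ib\Delta}=1+O(\delta+2^{-\beta n_0}),
\]
with an absolute constant, where $\Delta$ is one of the values in \eqref{eq:UNI}. This is impossible if $C_3$ is large and $\eta$ is small. So $|\bar V|^2\le(1-\eta)\bar H$ on all of $[wv]$ or on all of $[wv']$. Define $\chi$ accordingly. This is consistent, because different stopping words have disjoint cylinders.

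It remains to check the regularity conditions. Let $w$ now be any small word, and let $c,c'\in[w]$. For $|g|=n_0$ we have $D(gw)\le D(w)/8$. Also, taking $a'$ empty in the definition of $\Delta$,
\[
b\,|r_{n_0}(gc)-r_{n_0}(gc')|\le b\osc(w)\le D(w).
\]
Comparing the sums term by term and using the Cauchy--Schwarz inequality, we obtain
\begin{gather*}
\bar H(c)\le e^{C_*D(w)/2}\bar H(c'),\\
|\bar V(c)-\bar V(c')|\le\bigl(\tfrac14C_*+2C_J+1\bigr)D(w)\sqrt{\bar H(c')}=\tfrac12C_*D(w)\sqrt{\bar H(c')}.
\end{gather*}
Since $\chi\ge\frac14$, the second condition in the definition of $\mathcal C$ follows.

The first condition follows if $\chi$ is constant on $[w]$. If it is not, then $w$ is a proper prefix of $\tilde wv$ or $\tilde wv'$ for some good $\tilde w$. As $v$ and $v'$ differ only in the last letter, \eqref{eq:UNI} gives $D(w)\ge b\osc(w)\ge e^{-C_2T}$. So it suffices to require $(1-\eta)^{-1}\le\exp(\frac12C_*e^{-C_2T})$.
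\end{proof}

\subsection{Most stopping words are good}

Fix a sequence $c$, and write $(k,j]$ for the word $c_{k+1}\cdots c_j$. For $k\ge0$, let $(k,j(k)]$ be the stopping word of $\sigma^kc$. Call $k$ \emph{good} if this word is good.

\begin{lemma}\label{lem:count}
There is $C$, independent of $T$, such that the following holds for large $T$, $b\ge b_0(T)$ and $n\ge C\log b$. Outside a set of measure $e^{-\gamma_Tn}$, where $\gamma_T>0$, all but at most $Cn/T^2$ of the integers $k\in[0,n)$ are good.
\end{lemma}

\begin{proof}
Put $\ell_i=\log(1/p(c_i))$ and $Z=\sum_{i\le4n}\ell_i\mathbf 1_{\{\ell_i>T\}}$. Given the preceding letters, the probability that $c_i=e$ is at most $Cp(e)$. By Proposition~\ref{prop:letters}(ii),
\[
\int e^{\vartheta Z/2}\,d\mu\le\bigl(1+Ce^{-\vartheta T/2}\bigr)^{4n}.
\]
For large $T$, Markov's inequality gives $Z\le n/T^3$ outside a set of measure $e^{-\gamma_Tn}$. Assume that this bound holds.

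Call an integer $j$ \emph{calm} if $\ell_i\le T+|i-j|/2$ for all $1\le i\le4n$. At most $5Z$ integers are not calm. If $0\le k<j\le4n$ are calm, then $E((k,j])\le Ce^T\le e^{2T}$. Also $j(k)\le2n$ for $k<n$. So it suffices to count the calm $k<n$ for which $j(k)$ is not calm.

For such $k$ we have $k\le j_1<j(k)<j_2\le3n$, where $j_1$ and $j_2$ are consecutive calm integers. Fix $j_1,j_2$ and put $L=\sum_{j_1<i\le j_2}\ell_i$. Discard the at most $\ell_0$ values of $k$ with $j_1-k<\ell_0$. For the others, $(k,j_1]$ is not small and $(k,j_2]$ is small, and both words have $E\le e^{2T}$. By \eqref{eq:notsmall}, \eqref{eq:Theta2} and \eqref{eq:M},
\[
\frac1{2C_*}\le b\,\Theta((k,j_1])\le e^{C(T+L)}\,b\,\Theta((k,j_2])\le e^{C(T+L)} .
\]
By \eqref{eq:Theta1}, $\Theta((k,j_1])$ at least doubles when $k$ increases by one. Hence at most $C(T+L)$ values of $k$ correspond to the pair $j_1,j_2$.

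Sum over all pairs with $j_2>j_1+1$. There are at most $5Z$ such pairs, and the intervals $(j_1,j_2]$ contain at most $10Z$ indices in total. So the sum of $T+L$ is at most $CTZ\le Cn/T^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dolgopyat}]
Since $n_0=O(T)$, we can fix $T$ so large that the number $Cn/T^2$ in Lemma~\ref{lem:count} is at most $n/(2n_0)$. Constants may now depend on $T$. The operator $\LL_{ib}$ is a contraction on $L^2(\mu)$. So we may assume that $n\ge C\log b$ and that $n$ is a multiple of $n_0$.

Let $\|f\|_\beta=1$. Then $(f,1)\in\mathcal C$. Applying Lemma~\ref{lem:block} repeatedly gives functions $\chi_k$, for $k=0,n_0,\dots,n-n_0$, such that
\[
\int|\LL_{ib}^nf|^2\,d\mu\le\int\prod_k\chi_k(\sigma^kc)\,d\mu(c).
\]
Outside a set of measure $e^{-\gamma_Tn}$, at least $n/(2n_0)$ of these $k$ are good.

Distinct good multiples $k<k'$ of $n_0$ have distinct endpoints. Indeed, if $j(k)=j(k')=j$, then \eqref{eq:UNI} and \eqref{eq:Theta1} would give
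\[
e^{-C_2T}\le b\,\Theta((k,j])\le2^{-n_0}b\,\Theta((k',j])\le2^{-n_0},
\]
which is false for large $C_3$.

Now reveal the letters of $c$ one at a time. Whether $k$ is good with $j(k)=j$ is known at time $j$. In that case $\chi_k(\sigma^kc)=1-\eta$ provided that the next letters spell a word that is already determined. This word lies in $\A_0$ and has length at most $2C_1T$. By Proposition~\ref{prop:symbolic}(i), it occurs with conditional probability at least some $c_1>0$.

Select these endpoints greedily, keeping successive ones at least $2C_1T$ apart. Outside the exceptional set, at least $c_2n$ are selected, where $c_2>0$. Conditioning successively at the selected times, we find that the integral is at most
\[
e^{-\gamma_Tn}+(1-c_1\eta)^{\lfloor c_2n\rfloor}.\qedhere
\]
\end{proof}

\section{Completion on the standard three-torus}\label{sec:completion}

\subsection{From transfer operators to correlations}

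The passage from Proposition~\ref{prop:dolgopyat} to mixing follows \cite{Po,D}. We give the argument because our roof is unbounded and only H\"older.

\begin{lemma}\label{lem:resolvent}
There is $\sigma_0>0$ such that $\sum_n\LL_\zeta^n$, regarded as an operator from H\"older functions to $L^2(\mu)$, extends meromorphically from $\operatorname{Re}\zeta>0$ to the strip $|\operatorname{Re}\zeta|<\sigma_0$. Its only pole there is a simple pole at $0$. Its norm is $O(|\zeta|^C)$ for $|\zeta|\ge1$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:letters}(ii), $\LL_\zeta$ is holomorphic in a strip about the imaginary axis, where $\|\LL^n_\zeta f\|_\infty\le e^{Cn}\|f\|_\infty$. For $|b|\ge b_0+1$, apply the two-constants theorem to $\zeta\mapsto\LL_\zeta^nf$ on the two halves of a disc of fixed radius about $ib$. With Proposition~\ref{prop:dolgopyat}, this gives
\[
\|\LL^n_\zeta f\|_{L^2}\le C|b|^Ce^{-\gamma n/2}\|f\|_\beta\qquad(\operatorname{Im}\zeta=b,\ |\operatorname{Re}\zeta|\le\sigma_0)
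\]
for small $\sigma_0$.

For each real $b$, the operator $\LL_{ib}$ is quasi-compact on H\"older functions. Its spectral radius is less than one unless
\[
e^{-ibr}=e^{i\phi}\,g\circ\sigma/g
\]
for a constant $\phi$ and a H\"older function $g$ with $|g|=1$; see \cite{AD}. Such an identity would give
\[
e^{-ib\Delta(a,a';w;c,c')}=\frac{g(awc')\,g(a'wc)}{g(awc)\,g(a'wc')}\longrightarrow1\qquad\text{as }|a|=|a'|\to\infty .
\]
Let $b\ne0$, and choose $w$ so long that $|b|\osc(w)\le1$. Then Proposition~\ref{prop:lower} excludes this limit.

Near $\zeta=0$, the leading eigenvalue of $\LL_\zeta$ is simple and analytic, with derivative $-\int r\,d\mu\ne0$ at $0$. Compactness of the segment $|b|\le b_0+1$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:persist}]
First let $f,g$ be smooth, with $\int f\,dm=0$. Define
\[
f_\zeta(\mathbf e)=e^{-\zeta\chi_0(\mathbf e)}\int_0^{\mathcal R(\mathbf e)}e^{\zeta t}f(\varphi^t\pi\mathbf e)\,dt,
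\]
and define $g_{-\zeta}$ in the same way. Let $\widehat C(\zeta)$ be the Laplace transform of $\Corr_Y(f,g;t)$. For $\operatorname{Re}\zeta>0$, decomposing by the number of returns gives
\begin{equation}\label{eq:laplace}
\widehat C(\zeta)\int\mathcal R\,d\mu=I_0(\zeta)+\sum_{n\ge1}\int f_\zeta\,e^{-\zeta r_n}\,(g_{-\zeta}\circ\sigma^n)\,d\mu .
\end{equation}
The term $I_0$ comes from pairs of times within one return. It is holomorphic and bounded in a strip, because $\mathcal R$ has an exponential moment.

If two sequences agree for $-k<i\le k$, their images under $\pi$ and their values of $\mathcal R$ differ by $O(2^{-k})$. Also $\Lip(\varphi^t)\le e^{Ct}$. Fix $\beta$ small, and then $\sigma_0$ small compared with $\beta$. Replacing the letters outside $(-k,k]$ by a fixed letter and telescoping, we can write $f_\zeta=\sum_{k\ge1}f^k$. Here $f^k$ is holomorphic in $\zeta$, depends only on the letters in $(-k,k]$, and satisfies
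\[
|f^k|\le C(1+|\zeta|)\,2^{-\beta k}\,p(e_1)^{-\vartheta/8}\,\|f\|_{C^1}\qquad(|\operatorname{Re}\zeta|\le\sigma_0).
\]
Write $g_{-\zeta}=\sum_{l\ge1}g^l$ likewise.

Insert these series in \eqref{eq:laplace}. Up to a factor $C(1+|\zeta|)^2\|f\|_{C^1}\|g\|_{C^1}$, the terms with $n<k+l$ are at most $2^{-\beta(k+l)}e^{C\sigma_0n}$. These bounds are summable. For $n\ge k+l$, the corresponding term equals $\int(\LL_\zeta^{n-k-l}F_k)\,G_l\,d\mu$, where
\[
F_k=\LL^{2k}\bigl((f^ke^{-\zeta r_k})\circ\sigma^k\bigr),\qquad G_l=e^{-\zeta r_l}\,(g^l\circ\sigma^l)
\]
are functions of one-sided sequences. They satisfy
\[
\|F_k\|_\beta\le C(1+|\zeta|)^22^{-\beta k/2}\|f\|_{C^1},\qquad
\|G_l\|_{L^2}\le C(1+|\zeta|)\,2^{-\beta l/2}\|g\|_{C^1}.
\]

By Lemma~\ref{lem:resolvent}, $\widehat C$ extends to $|\operatorname{Re}\zeta|<\sigma_0$ with at most a simple pole at $0$. The flow is ergodic because $\mu$ is, and $f$ has mean zero, so the residue vanishes. We conclude that, after decreasing $\sigma_0<1$,
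\[
|\widehat C(\zeta)|\le C(1+|\zeta|)^{q}\|f\|_{C^1}\|g\|_{C^1}\qquad(|\operatorname{Re}\zeta|\le\sigma_0)
\]
for some integer $q$.

Apply this with $(1+Y)^{q+2}g$ in place of $g$. Integration by parts shows that $\widehat C$ is the sum of two functions. One is $O((1+|\zeta|)^{-2})$ in the strip. The other is the Laplace transform of $e^{-t}$ times a polynomial. Shifting the contour of inversion gives
\[
|\Corr_Y(f,g;t)|\le Ce^{-\sigma_0t}\|f\|_{C^{q+3}}\|g\|_{C^{q+3}} .
\]

For $f,g\in C^\alpha$, mollify at scale $\delta$. The correlation changes by $O(\delta^\alpha)$, uniformly in $t$. The bound for the mollified functions is $O(\delta^{-2q-6}e^{-\sigma_0t})$. Taking $\delta=e^{-\sigma_0t/(2q+6+\alpha)}$ proves the theorem.
\end{proof}

\subsection{Symmetric fields, Fourier truncations and viscous flows}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be given by Proposition~\ref{prop:symmetric}. Each axis is fixed pointwise by a rotation of order three, so every $Y\in\mathfrak X_G$ is tangent to it. If $Y$ is close to $X$, its restriction to the axis is close to $-\lambda\sin2z\,\partial_z$, by \eqref{eq:core}. Hence the connections persist. By Theorem~\ref{thm:persist}, a whole neighborhood $\mathcal U$ of $X$ in $\mathfrak X_G$ consists of exponentially mixing fields.

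Projection onto the frequencies $|k|\le R$ commutes with the divergence and with the isometries of $\T^3$. So the truncations of $X$ lie in $\mathfrak X_G$. They converge to $X$ in $C^\infty$, and therefore belong to $\mathcal U$ for all large $R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:NS}]
Choose a trigonometric polynomial $Y\in\mathcal U$ and put $\mathbf f=-\Delta Y$. There is $k$ such that $\mathcal U$ contains every field in $\mathfrak X_G$ that is close enough to $Y$ in $C^k$. Fields in $\mathfrak X_G$ have mean zero, since the linear parts of $G$ fix no nonzero vector.

Let $\mathbb P$ be the Leray projection. With $\mathbf u=\mathbf v/\nu$, the equation becomes
\[
\mathbf v=Y-\nu^{-2}(-\Delta)^{-1}\mathbb P\bigl((\mathbf v\cdot\nabla)\mathbf v\bigr).
\]
For large $\nu$, the right side is a contraction of the unit ball about $Y$ in the $G$-invariant divergence-free subspace of $H^{k+2}$. Its fixed point is smooth by elliptic regularity, and it is within $O(\nu^{-2})$ of $Y$ in $C^k$. Thus $\mathbf v\in\mathcal U$. Multiplying a field by $1/\nu$ only rescales time, so $\mathbf u$ is exponentially mixing.

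The difference $\mathbf w$ between $\mathbf u$ and another smooth mean-zero solution satisfies $\nu\|\nabla\mathbf w\|_2^2\le\|\nabla\mathbf u\|_\infty\|\mathbf w\|_2^2$. For large $\nu$, the Poincar\'e inequality gives $\mathbf w=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} J.~Aaronson and M.~Denker, Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps, \emph{Stoch. Dyn.} 1 (2001).
\bibitem{AW} R.~Adler and B.~Weiss, \emph{Similarity of automorphisms of the torus}, Mem. Amer. Math. Soc. 98 (1970).
\bibitem{AM} V.~Ara\'ujo and I.~Melbourne, Exponential decay of correlations for nonuniformly hyperbolic flows with a $C^{1+\alpha}$ stable foliation, including the classical Lorenz attractor, \emph{Ann. Henri Poincar\'e} 17 (2016).
\bibitem{ArM} A.~Arbieto and C.~Matheus, A pasting lemma and some applications for conservative systems, \emph{Ergodic Theory Dynam. Systems} 27 (2007).
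\bibitem{AGY} A.~Avila, S.~Gou\"ezel and J.-C.~Yoccoz, Exponential mixing for the Teichm\"uller flow, \emph{Publ. Math. IH\'ES} 104 (2006).
\bibitem{BT} P.~Berger and D.~Turaev, On Herman's positive entropy conjecture, \emph{Adv. Math.} 349 (2019).
\bibitem{BCG} A.~Blumenthal, M.~Coti Zelati and R.~Gvalani, Exponential mixing for random dynamical systems and an example of Pierrehumbert, \emph{Ann. Probab.} 51 (2023).
\bibitem{CHK} D.~Cooper, C.~Hodgson and S.~Kerckhoff, \emph{Three-dimensional orbifolds and cone-manifolds}, MSJ Memoirs 5, 2000.
\bibitem{D} D.~Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} 147 (1998).
\bibitem{ABC} T.~Dombre, U.~Frisch, J.~Greene, M.~H\'enon, A.~Mehr and A.~Soward, Chaotic streamlines in the ABC flows, \emph{J. Fluid Mech.} 167 (1986).
\bibitem{Du} W.~Dunbar, Geometric orbifolds, \emph{Rev. Mat. Univ. Complut. Madrid} 1 (1988).
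\bibitem{ELM} T.~Elgindi, K.~Liss and J.~Mattingly, Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\T^2$, \emph{Duke Math. J.} 174 (2025).
\bibitem{EZ} T.~Elgindi and A.~Zlato\v s, Universal mixers in all dimensions, \emph{Adv. Math.} 356 (2019).
\bibitem{FH} P.~Foulon and B.~Hasselblatt, Zygmund strong foliations, \emph{Israel J. Math.} 138 (2003).
\bibitem{Fr} D.~Fried, Transitive Anosov flows and pseudo-Anosov maps, \emph{Topology} 22 (1983).
\bibitem{JZ} N.~Jiang and W.~Zhang, A smooth autonomous flow with exponential mixing on the three-torus, arXiv:2610.15717 (2026).
\bibitem{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.
\bibitem{MU} R.~D.~Mauldin and M.~Urba\'nski, \emph{Graph directed Markov systems}, Cambridge University Press, 2003.
\bibitem{Mo} J.~Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965).
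\bibitem{PY} J.~Palis and J.-C.~Yoccoz, Non-uniformly hyperbolic horseshoes arising from bifurcations of Poincar\'e heteroclinic cycles, \emph{Publ. Math. IH\'ES} 110 (2009).
\bibitem{Po} M.~Pollicott, On the rate of mixing of Axiom A flows, \emph{Invent. Math.} 81 (1985).
\bibitem{T} M.~Tsujii, Exponential mixing for generic volume-preserving Anosov flows in dimension three, \emph{J. Math. Soc. Japan} 70 (2018).
\bibitem{TZ} M.~Tsujii and Z.~Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \emph{Ann. of Math.} 197 (2023).
\end{thebibliography}

\end{document}
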